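\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\conv}{\mathrm{conv}\,}
\newcommand{\inte}{\mathrm{int}\,}
\newcommand{\ee}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{CHARACTERIZATIONS OF THE HOLMES-THOMPSON AREA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to a constant factor, the Holmes-Thompson area is shown to be the only notion of area in normed spaces that gives each unit sphere the same area as the unit sphere of the dual space. This answers a question of Thompson in all dimensions. It is also the only area that always has a Crofton formula, and the only one for which hyperplanes are minimizing in all projective Finsler spaces. A characterization of the projection body operator that does not involve valuations is obtained along the way.
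\end{abstract}

\maketitle

\section{Introduction}

A norm on $\R^n$ determines the lengths of curves, but when $n\ge 3$ it leaves open how the area of a hypersurface should be measured. Busemann \cite{Bus47} argued for Hausdorff measure. Holmes and Thompson \cite{HT79} made another choice, and further ones are due to Gromov \cite{Gro83} and Bernig \cite{Ber14}, among others. All of these fit into one scheme. One fixes a continuous function $f$ on the $o$-symmetric (i.e., origin-symmetric) convex bodies in $\R^{n-1}$ that transforms like volume under linear maps. If the norm has unit ball $B$, with polar body $B^\circ$, then Euclidean area in a hyperplane with normal $u$ is multiplied by $f(B^\circ|u^\perp)$, where the bar denotes orthogonal projection. We call any such $f$ an {\em area}. Apart from normalizing constants, the Busemann area is $f(D)=1/V(D^\circ)$ and the Holmes-Thompson area is volume itself, $f(D)=V(D)$. Accounts of the subject are given in \cite{APT04} and \cite{Tho96}.

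Three theorems explain much of the interest in the Holmes-Thompson area. The first, from \cite{HT79}, is that the unit spheres of a normed space and of its dual have equal areas. This was a forerunner of the symplectic methods with which \'Alvarez Paiva \cite{AP06b} proved Sch\"affer's conjecture on the girth of dual spheres. The second is that in every normed space the area of a hypersurface can be found by counting its intersections with lines, that is, there is a Crofton formula with a nonnegative measure; see Schneider and Wieacker \cite{SW97}. The third is that hyperplanes minimize area in every Finsler space whose geodesics are straight lines; see \'Alvarez Paiva and Fernandes \cite{APF98}.

It is natural to ask whether any other area behaves as well. For the first property the question goes back to Thompson; see the problem collections \cite[Chapter~10]{Tho96} and \cite{AP06a}. For the second, Schneider \cite{Sch97} exhibited individual normed spaces in which only multiples of the Holmes-Thompson area have a Crofton formula. This restricts $f$ at the norms that occur on hyperplanes of those spaces. For the third, \'Alvarez Paiva and Berck \cite{APB06} showed that the Busemann area fails. The one complete characterization of the Holmes-Thompson area known to us is due to Ludwig \cite{Lud10}, and assumes a valuation property.

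Our main result answers Thompson's question.

\smallskip

{\bf Theorem A}. {\em Let $n\ge 3$. An area assigns the same value to the unit sphere of each $n$-dimensional normed space and to that of its dual if and only if it is a constant multiple of the Holmes-Thompson area.}

\smallskip

No convexity, monotonicity, or differentiability of the area is assumed. Theorem~\ref{thmDual} is stronger in two respects. The two spheres may be measured by different functions $f$ and $g$, and these need only be continuous and invariant under orthogonal maps.

Our approach to Theorem~B below was suggested by the characterization of Blaschke addition $\sharp$ due to Gardner, Parapatits, and Schuster \cite{GPS14}. They use the fact that the projection body operator $\Pi$ is linear in the surface area measure,
\begin{equation}\label{pik}
\Pi(K\,\sharp\,L)=\Pi K+\Pi L,
\end{equation}
to move their problem to the class of zonoids. There they show that linear covariance, together with the requirement that the output be a zonoid, leaves no freedom. We use the second half of this argument.

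Blaschke addition also appears in the proof of Theorem~A. As in (\ref{pik}), the area of the boundary of a convex body is Blaschke additive as long as the norm is fixed. The difficulty is that a change in the unit sphere also changes the norm and the dual sphere. We construct polytopes $Q_1,Q_2,Q_1',Q_2'$ that satisfy a Blaschke relation
$$Q_1'\,\sharp\,Q_2=Q_2'\,\sharp\,Q_1$$
and whose polars satisfy the same relation. When the four corresponding instances of the hypothesis are combined, nearly all the unknown values of $f$ cancel. What is left says that under local changes of a body, $f$ is an affine function of volume.

The second half of the argument in \cite{GPS14} leads to the following result.

\smallskip

{\bf Theorem B}. {\em Let $n\ge 3$. An area has a Crofton formula in each $n$-dimensional normed space if and only if it is a nonnegative multiple of the Holmes-Thompson area.}

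\smallskip

This is Theorem~\ref{thmCrofton}. It implies that the nonnegative multiples of $\Pi$ are the only continuous, $GL(n)$ contravariant maps from $o$-symmetric compact convex sets to $o$-symmetric zonoids; see Corollary~\ref{corPi}. Zonoids are also the tool for the third property, treated in Theorem~\ref{thmMin}.

\smallskip

{\bf Theorem C}. {\em Let $n\ge 3$. Hyperplanes minimize an area in each projective Finsler metric on $\R^n$ if and only if it is a nonnegative multiple of the Holmes-Thompson area.}

\smallskip

Section~\ref{prelim} fixes notation, and Section~\ref{properties} gives precise forms of the three properties. Theorems~B and~C are proved in Sections~\ref{SecCrofton} and~\ref{SecMin}, and Theorem~A in Section~\ref{SecDual}. The one statement called a proposition collects known facts.

\section{Definitions and preliminaries}\label{prelim}

We write $o$, $B^n$, $S^{n-1}$, and $e_1,\dots,e_n$ for the origin, unit ball, unit sphere, and standard basis of $\R^n$. Throughout, $k=n-1$, and $\R^k$ is identified with $\R^k\times\{0\}\subset\R^k\times\R=\R^n$. For a set $X$ we abbreviate $X\cup(-X)$ to $\pm X$. The orthogonal projection of $X$ onto the hyperplane $u^\perp$ is $X|u^\perp$. Standard facts quoted without reference can be found in \cite{Sch14}.

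Let $\cK^n_s$ be the class of nonempty $o$-symmetric compact convex sets in $\R^n$, and let $\cK^n_{os}$ consist of those with interior points. Both carry the Hausdorff metric $\delta$. The support function of $K$ is $h_K$, its polar is $K^\circ$, and $V$ denotes volume in the dimension indicated by the context. For $K\in\cK^n_{os}$ and $u\ne o$,
\begin{equation}\label{polar}
K|u^\perp\ \text{ is the polar, in $u^\perp$, of }\ K^\circ\cap u^\perp .
\end{equation}
The support functions of the bodies of class $C^2_+$ in $\cK^n_{os}$ form an open convex subset of the space of even $C^2$ functions on $S^{n-1}$. These bodies are strictly convex and are dense in $\cK^n_{os}$.

The {\em normal cone} of a polytope $T$ at a vertex $p$ is
$$N(T,p)=\{z:p\cdot z=h_T(z)\}.$$
Its interior consists of those $z$ for which $p$ is the only maximizer of $x\cdot z$ over $x\in T$. If $T$ has interior points, then $N(T,p)$ contains no line.

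The {\em surface area measure} of $K\in\cK^n_{os}$ is denoted by $S(K,\cdot)$. For a polytope, it gives each outer unit facet normal a mass equal to the volume of that facet. The {\em Blaschke sum} $K\,\sharp\,L\in\cK^n_{os}$ is the body with surface area measure $S(K,\cdot)+S(L,\cdot)$. The {\em projection body} of $K\in\cK^n_s$ is defined by $h_{\Pi K}(u)=V(K|u^\perp)$ for $u\in S^{n-1}$, the volume being $(n-1)$-dimensional. For $K\in\cK^n_{os}$, Cauchy's formula states that
\begin{equation}\label{Cauchy}
h_{\Pi K}(u)=\frac12\int_{S^{n-1}}|u\cdot v|\,dS(K,v).
\end{equation}
A map $\Phi:\cK^n_s\to\cK^n_s$ is {\em $GL(n)$ contravariant} if $\Phi(\phi K)=|\det\phi|\,\phi^{-t}\Phi K$ for all $\phi\in GL(n)$, or equivalently if
\begin{equation}\label{contra}
h_{\Phi(\phi K)}(\phi u)=|\det\phi|\,h_{\Phi K}(u)
\end{equation}
for all $\phi$, $K$, and $u$. The map $\Pi$ is continuous and $GL(n)$ contravariant.

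A set $Z\in\cK^n_s$ is a {\em zonoid} if
$$h_Z(u)=\int_{S^{n-1}}|u\cdot v|\,d\rho(v)$$
for a finite, even, nonnegative Borel measure $\rho$. This {\em generating measure} is unique. Zonoids are exactly the limits of finite Minkowski sums of segments, and projection bodies are zonoids. The bodies $L\in\cK^n_{os}$ for which there are zonoids $Z,Z'$ with $L+Z=Z'$ are dense in $\cK^n_{os}$. See \cite[Section~3.5]{Sch14}.

\section{Properties of areas}\label{properties}

Let $k\ge1$. A {\em $k$-density} is a continuous, $O(k)$ invariant function $f:\cK^k_{os}\to\R$. It is a {\em $k$-area} if
\begin{equation}\label{cov}
f(\phi D)=|\det\phi|\,f(D)
\end{equation}
for all $\phi\in GL(k)$ and $D\in\cK^k_{os}$. Every $1$-area is a multiple of $V$, which is why the theorems are stated for $n\ge3$. The {\em Holmes-Thompson area} is $V/V(B^k)$.

A $k$-density can be evaluated at an $o$-symmetric convex body in any $k$-dimensional subspace of $\R^n$. For $K\in\cK^n_{os}$ and $u\neq o$, put
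$$f_K(u)=|u|\,f(K|u^\perp).$$
This is even and positively homogeneous in $u$, and jointly continuous in $K$ and $u$. For $f=V$ it equals $h_{\Pi K}(u)$. If $f$ is an area, then
\begin{equation}\label{trans}
f_{\phi K}(\phi u)=|\det\phi|\,f_K(u)
\end{equation}
for $\phi\in GL(n)$. Indeed, this holds for $V$ by (\ref{contra}), the quotient $f/V$ is a linear invariant, and $(\phi K)|(\phi u)^\perp$ is a linear image of $K|u^\perp$.

For $K,L\in\cK^n_{os}$, let
$$A_f(K,L)=\int_{S^{n-1}}f_L(u)\,dS(K,u).$$
This is the area of $\partial K$ in the normed space with unit ball $L^\circ$. It is Blaschke additive in $K$.

By a {\em Finsler metric} we mean a continuous map $p\mapsto K(p)$ from $\R^n$ to $\cK^n_{os}$. A curve $\gamma$ then has length $\int h_{K(\gamma)}(\gamma')$. The $f$-area of a polyhedral hypersurface with unit normal $u(p)$ is the integral of $f_{K(p)}(u(p))$ with respect to Euclidean area. The metric is {\em projective} if line segments are shortest curves. It is {\em smooth} if $h_{K(p)}(v)$ is $C^\infty$ in $(p,v)$ for $v\ne o$ and each $K(p)$ is of class $C^2_+$.

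We consider the following properties of $f$.

\medskip

1. (Duality) $A_f(K,K^\circ)=A_f(K^\circ,K)$ for all $K\in\cK^n_{os}$.

2. (Crofton) For each $K\in\cK^n_{os}$, $f_K$ is the support function of a zonoid.

3. (Minimality) In each smooth projective Finsler metric on $\R^n$, the $f$-area of a facet of an $n$-dimensional convex polytope is at most the sum of the $f$-areas of the other facets.

\medskip

Property~2 holds precisely when, in each normed space, the area of a hypersurface is the integral of its number of intersections with a line, taken with respect to a nonnegative translation invariant measure on lines; see \cite{SW97}. Property~3 is a weak form of the statement that hyperplanes minimize area, since only convex polyhedral competitors are admitted.

\begin{prp}\label{known}
Each nonnegative multiple of $V$ has Properties~1, 2, and~3.
\end{prp}

\begin{proof}
Property~2 is (\ref{Cauchy}). The same formula gives
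\begin{equation}\label{sym}
A_V(K,L)=\frac12\int_{S^{n-1}}\int_{S^{n-1}}|u\cdot v|\,dS(K,u)\,dS(L,v)=A_V(L,K),
\end{equation}
and hence Property~1. For a smooth projective Finsler metric, there is a nonnegative measure on lines such that the Holmes-Thompson area of each $(n-1)$-dimensional compact convex set is the measure of the lines that meet it; see \cite{APF98} and \cite{Sch02}. A line that meets one facet of a polytope also meets another, so Property~3 follows.
\end{proof}

\begin{lem}\label{smooth}
If $f$ has the minimality property, then the inequality in Property~3 holds in every projective Finsler metric, smooth or not.
\end{lem}

\begin{proof}
Let $H(p,v)=h_{K(p)}(v)$ be projective. Choose smooth probability measures $\tau_j$ on the affine group whose compact supports shrink to the identity, and let
$$H_j(p,v)=\int H(\phi p+b,\phi v)\,d\tau_j(\phi,b)+|v|/j.$$
Segments are shortest for each term, so $H_j$ is projective. The affine group is transitive on the pairs $(p,v)$ with $v\neq o$, so $H_j$ is $C^\infty$ there. The last term ensures that $H_j(p,\cdot)$ is the support function of a body of class $C^2_+$. Finally, $H_j\to H$ locally uniformly, so the $f$-areas of the facets of a fixed polytope converge.
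\end{proof}

\section{Crofton formulas and the projection body operator}\label{SecCrofton}

\begin{thm}\label{thmCrofton}
A $k$-area has the Crofton property if and only if it equals $cV$ for some $c\ge0$.
\end{thm}

\begin{proof}
One direction is in Proposition~\ref{known}. For the other we use induction on $k$, the case $k=1$ being clear. Let $k\ge2$ and let $f$ have the Crofton property. Define a $(k-1)$-area by
$$f'(L)=f\left(\conv(L\cup\{\pm e_k\})\right).$$
Given $D\in\cK^k_{os}$, let $K=\conv(D\cup\{\pm e_n\})$. For $v\in\R^k$,
\begin{equation}\label{cone}
f_K(v,0)=f'_D(v)\quad\text{and}\quad f_K(v,1)=f\left(\conv(D\cup\{\pm v\})\right).
\end{equation}
The first equation is immediate, and the second is (\ref{trans}) for the shear $\phi(x,t)=(x-tv,t)$. A projection of a zonoid is a zonoid, so the first equation shows that $f'$ has the Crofton property. By induction, $f'=(2c/k)V$ for some $c\ge0$. In particular, $f=cV$ on all dilatates of the cross-polytope $\conv\{\pm e_1,\dots,\pm e_k\}$.

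Now let $D$ be a polytope. Let its facets have unit normals $\pm u_j$ and volumes $a_j$, $j=1,\dots,m$, and put $h_j=h_D(u_j)$. By assumption, there is an even nonnegative measure $\rho$ with
$$f_K(v,t)=\int_{S^{n-1}}|x\cdot v+st|\,d\rho(x,s).$$
Setting $t=0$ and using (\ref{Cauchy}) and (\ref{cone}), we find that
$$\int_{S^{n-1}}|x\cdot v|\,d\rho(x,s)=\frac{2c}{k}\sum_{j=1}^m a_j|u_j\cdot v|.$$
By the uniqueness of generating measures in $\R^k$, the measure $\rho$ is concentrated on the points $(x,s)$ for which $x$ lies in one of the lines $\R u_j$, and the integral of $|x|$ over those with $x\in\R u_j$ is $2ca_j/k$. Consequently
\begin{equation}\label{ridge}
f_K(v,1)=b+\sum_{j=1}^m\psi_j(u_j\cdot v),
\end{equation}
where $b$ is a constant and $\psi_j:\R\to\R$ is convex with Lipschitz constant at most $2ca_j/k$.

By (\ref{cone}), the left side of (\ref{ridge}) is even in $v$, so we may replace each $\psi_j$ by its even part. The left side is also constant on $D$. Each convex summand is therefore affine on $D$, and being even, $\psi_j$ is constant on $[-h_j,h_j]$. It follows that
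\begin{equation}\label{incf}
f\left(\conv(D\cup\{\pm v\})\right)-f(D)\le\frac{2c}{k}\sum_{j=1}^m a_j\max\{|u_j\cdot v|-h_j,0\}.
\end{equation}

For each $j$, the polytope $K$ has four facets with normals $(\pm u_j,\pm h_j)$, each of volume $a_j(1+h_j^2)^{1/2}/k$. Thus (\ref{Cauchy}) and (\ref{cone}), the latter for $V$, give
$$V\left(\conv(D\cup\{\pm v\})\right)=h_{\Pi K}(v,1)=\frac2k\sum_{j=1}^m a_j\max\{|u_j\cdot v|,h_j\}.$$
So the right side of (\ref{incf}) is $c$ times the increase in volume. Adding pairs of vertices one at a time, we see that $cV-f$ is nondecreasing under inclusion on the polytopes in $\cK^k_{os}$. Each such polytope lies between two dilatates of the cross-polytope, at which $cV-f$ vanishes. Hence $f=cV$ on polytopes, and by continuity on $\cK^k_{os}$.
\end{proof}

The next result is a counterpart, for contravariant operators, of \cite[Theorem~B]{GPS14}. It may be compared with Ludwig's characterization \cite{Lud02} of $\Pi$ among valuations. The passage from linear maps to projections in the proof is that of Gardner, Hug, and Weil \cite[Lemma~4.1]{GHW13}.

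\begin{cor}\label{corPi}
Let $n\ge3$. A map $\Phi:\cK^n_s\to\cK^n_s$ is continuous, $GL(n)$ contravariant, and takes only zonoids as values if and only if $\Phi=c\,\Pi$ for some $c\ge0$.
\end{cor}

\begin{proof}
Let $\Phi$ have the three properties, and let $\phi_\ee(x,t)=(x,\ee t)$ for $\ee>0$. By (\ref{contra}), $h_{\Phi(\phi_\ee K)}(e_n)=h_{\Phi K}(e_n)$. Letting $\ee\to0$, we obtain
$$h_{\Phi K}(e_n)=h_{\Phi(K|e_n^\perp)}(e_n).$$
Put $f(D)=h_{\Phi D}(e_n)$ for $D\in\cK^k_{os}$. Applying (\ref{contra}) to maps that fix $e_n$ and preserve $\R^k$ shows that $f$ is a $k$-area. Applying it to orthogonal maps then gives $h_{\Phi K}=f_K$ for $K\in\cK^n_{os}$. By Theorem~\ref{thmCrofton}, $\Phi=c\,\Pi$ on $\cK^n_{os}$, and hence on $\cK^n_s$. The converse was noted in Section~\ref{prelim}.
\end{proof}

Each of the three hypotheses in Corollary~\ref{corPi} is needed.

\begin{ex}\label{exBus}
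Let $f(D)=1/V(D^\circ)$. By Busemann's theorem on the convexity of intersection bodies (see \cite[Chapter~7]{Tho96}), $f_K$ is the support function of a body $\Phi K$. The quotient $f/V$ is bounded, by John's theorem, so $f$ extends continuously by zero to sets of lower dimension. Then $\Phi$ extends to a continuous, $GL(n)$ contravariant map on $\cK^n_s$. It is not a multiple of $\Pi$, since $V(D)V(D^\circ)$ is not constant when $k\ge2$.
\end{ex}

\begin{ex}\label{exMahler}
Let $\Phi K=V(K)V(K^\circ)\,\Pi K$ for $K\in\cK^n_{os}$, and let $\Phi K=\{o\}$ otherwise. This map is $GL(n)$ contravariant, its values are zonoids, and it is continuous on $\cK^n_{os}$. Thus continuity at sets of lower dimension cannot be dispensed with.
\end{ex}

\begin{ex}\label{exWidth}
Let $f$ be mean width in $\R^k$. Then $f_K$ is the support function of a zonoid, a multiple of the projection body of order one of $K$. This defines a continuous map on $\cK^n_s$ that commutes with orthogonal maps and is not a multiple of $\Pi$ when $n\ge3$. The example also shows that Theorem~\ref{thmCrofton} is false for densities.
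\end{ex}

\section{A characterization by minimality}\label{SecMin}

For a $k$-area $f$ with $k\ge2$, define a $(k-1)$-area by $\widehat f(L)=f(L\times[-1,1])$.

\begin{lem}\label{segment}
Let $k\ge2$ and let $f$ be a $k$-area such that
\begin{equation}\label{seg}
f(L+[-v,v])-f(L)=|v|\,\widehat f(L|v^\perp)
\end{equation}
for all $L\in\cK^k_{os}$ and $v\in\R^k\setminus\{o\}$. Then $f$ is a multiple of $V$.
\end{lem}

\begin{proof}
If $k=2$, then $\widehat f$ is a multiple of $V$. If $k\ge3$, apply (\ref{seg}) to $L=L'\times[-1,1]$ and $v\in\R^{k-1}$. This shows that $\widehat f$ satisfies the hypothesis in dimension $k-1$. By induction, we may therefore assume that $\widehat f=2cV$ for some $c\in\R$.

Let $d=f-cV$. Then $d$ vanishes at the cube $C=[-1,1]^k$. Since
$$V(L+[-v,v])-V(L)=2|v|\,V(L|v^\perp),$$
the value of $d$ does not change when an $o$-symmetric segment is added to a body. By continuity, the same is true for a zonoid. If $L+Z=Z'$, where $Z$ and $Z'$ are zonoids, then
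$$d(L)=d(L+Z+C)=d(C+Z')=d(C)=0.$$
Such bodies $L$ are dense, so $d=0$.
\end{proof}

\begin{thm}\label{thmMin}
Let $n\ge3$. A $k$-area has the minimality property if and only if it equals $cV$ for some $c\ge0$.
\end{thm}

\begin{proof}
In view of Proposition~\ref{known}, we need only consider an area $f$ with the minimality property. Let $K\in\cK^n_{os}$, let $a:\R\to[0,1]$ be continuous, and put
$$K(p)=K+a(p_n)[-e_n,e_n].$$
A curve $\gamma$ has length $\int h_K(\gamma')+\int a(\gamma_n)|\gamma_n'|$. Segments minimize both terms, so the metric is projective and Lemma~\ref{smooth} applies.

Let $m\in\R$, $r\ne0$, and $R>1$. On the box where $|x_n|\le1$ and $|x_j|\le R$ for $2\le j\le n-1$, define
$$\psi(x_2,\dots,x_n)=\min\{1-|x_n|,R-|x_2|,\dots,R-|x_{n-1}|\}.$$
The graphs $x_1=mx_n$ and $x_1=mx_n+r\psi$ bound a convex polytope, and the first graph is a facet. Hence
\begin{equation}\label{graphs}
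\int f_{K(x)}(e_1-me_n)\le\int f_{K(x)}(e_1-me_n-r\nabla\psi),
\end{equation}
where the integrals are over the box. By dominated convergence, (\ref{graphs}) also holds when $a$ is the characteristic function of $(0,\infty)$.

For $i=0,1$, let
$$\ell_i(m)=f_{K+i[-e_n,e_n]}(e_1-me_n).$$
The integrands in (\ref{graphs}) are bounded independently of $R$, and $\psi=1-|x_n|$ except on a part of the box of relative volume $O(1/R)$. We divide by $(2R)^{n-2}$ and let $R\to\infty$. The constant functions $a=i$ give
$$2\ell_i(m)\le\ell_i(m+r)+\ell_i(m-r),$$
so the continuous functions $\ell_0$ and $\ell_1$ are convex. The characteristic function gives
$$\ell_0(m)+\ell_1(m)\le\ell_0(m+r)+\ell_1(m-r).$$
As $r$ may have either sign, $\ell_0'(m)=\ell_1'(m)$ wherever both derivatives exist. Therefore $\ell_1-\ell_0$ is constant. Since $K$ was arbitrary, (\ref{trans}) now shows that for all $K\in\cK^n_{os}$ and linearly independent $u,w\in\R^n$, the function
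$$f_{K+[-w,w]}-f_K$$
takes the same value at $u$ and at $u-w$.

Let $L\in\cK^k_{os}$ and take $K=L\times[-1,1]$, $u=e_n$, and $w=e_k+e_n$. With $L'=L|e_k^\perp\subset\R^{k-1}$, we obtain
$$f(L+[-e_k,e_k])-f(L)=f(L'\times[-2,2])-f(L'\times[-1,1])=\widehat f(L').$$
This is (\ref{seg}) for $v=e_k$, and the general case follows from (\ref{cov}). By Lemma~\ref{segment}, $f=cV$. Property~3 for the Euclidean metric forces $c\ge0$.
\end{proof}

\section{A characterization by duality}\label{SecDual}

In this section $n\ge3$. In the two lemmas, $f$ and $g$ are $k$-densities such that
\begin{equation}\label{dual}
A_f(Q,Q^\circ)=A_g(Q^\circ,Q)\quad\text{for all polytopes } Q\in\cK^n_{os}.
\end{equation}
Three bodies $D_1,D_2,D_3\in\cK^k_{os}$ are called {\em aligned} if the points $(V(D_i),f(D_i))$ lie on a line in $\R^2$. This condition is preserved under limits.

\begin{lem}\label{key}
Let $D_0\in\cK^k_{os}$ and $z_0\in\partial D_0$. There are $r,\eta>0$ such that any three polytopes $D_1,D_2,D_3\in\cK^k_{os}$ that satisfy $\delta(D_i,D_0)<\eta$ and coincide outside $\pm(z_0+rB^k)$ are aligned.
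\end{lem}

\begin{proof}
We shall realize $D_i$ as a projection of a polytope $P_i$ in $\R^n$, erect the same flat pyramids on two opposite facets of each $P_i$, and compute the effect on both sides of (\ref{dual}).

\smallskip

{\em Step 1: The choice of $r$ and $\eta$.}
Take $x_0\in D_0^\circ$ with $x_0\cdot z_0=1$, and let $p^-=-\frac9{10}x_0$. There are a closed ball $X\subset\inte D_0^\circ$ with center $-p^-$ and an open ball $W$ with center $z_0$ such that $W-W\subset\frac12D_0$ and
\begin{equation}\label{big}
p\cdot z>3/4\quad\text{for all } p\in X\text{ and } z\in W.
\end{equation}
Since $k\ge2$, there is a $\zeta\in W\cap\partial D_0$ that is not a multiple of $z_0$. Choose a $(k-1)$-dimensional simplex $\Delta\subset\inte X$, lying in a hyperplane orthogonal to $\zeta$, on which $x\cdot z_0$ has its maximum at a single vertex $p^+$. By (\ref{big}),
$$T_0=\conv(\Delta\cup\{p^-\})$$
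is a $k$-dimensional simplex, $\Delta$ is its facet with outer normal $\zeta$, and $x\cdot z_0$ is maximal on $T_0$ only at $p^+$ and minimal only at $p^-$.

Choose $r>0$ so that $U=z_0+2rB^k$ satisfies
$$U\subset W\cap\inte N(T_0,p^+)\quad\text{and}\quad -U\subset\inte N(T_0,p^-).$$
Choose $\eta>0$ so that for each $D\in\cK^k_{os}$ with $\delta(D,D_0)<\eta$,
\begin{equation}\label{eta}
W-W\subset\inte D,\qquad X\subset\inte D^\circ,
\end{equation}
and the ray from $o$ through $\zeta$ meets $\partial D$ in a point of $W$.

\smallskip

{\em Step 2: The polytopes $P_i$ and $Q_i$.}
Let $D_1,D_2,D_3$ be as in the statement. From now on, $i,j\in\{1,2,3\}$. After applying the same small rotation to all three polytopes, we may assume that none of their facet normals is orthogonal to $\zeta$, that they coincide outside $\pm U$, and that still $\delta(D_i,D_0)<\eta$.

For a point $y\in X\setminus T_0$, put $T=\conv(T_0\cup\{y\})$, $N=N(T,y)$, and
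$$Q_i=\conv\left(D_i^\circ\cup\pm(T\times\{1\})\right),$$
where the polar of $D_i$ is taken in $\R^k$. We claim that $y$ can be chosen so that for each $i$,

\smallskip

(i) $U\subset\inte N(T,p^+)$ and $-U\subset\inte N(T,p^-)$;

(ii) $N\cap\partial D_i\subset W$, and no nonzero vector in $N$ is orthogonal to a facet normal of $D_i$;

(iii) no facet normal of $Q_i$ is orthogonal to $(y,1)$.

\smallskip

Let $y$ approach the centroid of $\Delta$. Then (i) eventually holds, since $U$ is compact. Any limit of unit vectors in $N$ is an outer normal of $T_0$ at that centroid, and so equals $\zeta/|\zeta|$. Thus (ii) also eventually holds. A facet of $Q_i$ that contains $(y,1)$ or $-(y,1)$ satisfies (iii), because $o\in\inte Q_i$. Every other facet is spanned by points of a finite set that does not depend on $y$. So (iii) holds when $y$ avoids finitely many hyperplanes in $\R^k$, and the claim is proved.

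Let $P_i=Q_i^\circ$, so that
$$P_i=\{(z,s):z\in D_i,\ h_T(-z)-1\le s\le1-h_T(z)\}.$$
The vertices of $T$ lie in $\pm X$, so (\ref{eta}) gives $h_T<1$ on $D_i$. Therefore
\begin{equation}\label{proj}
P_i|e_n^\perp=D_i.
\end{equation}
The facets of $P_i$ are of two kinds. The {\em vertical} ones have normals $(x,0)$, where $x$ is a facet normal of $D_i$. The others are $F_i(p)$ and $-F_i(p)$, where $p$ is a vertex of $T$ and
$$F_i(p)=\{(z,1-p\cdot z):z\in D_i\cap N(T,p)\}$$
has outer normal $(p,1)$. By (i), $F_i(p)$ does not depend on $i$ unless $p$ is $p^+$ or $p^-$. For these two vertices,
\begin{equation}\label{facetvol}
V(F_i(p))-V(F_j(p))=\tfrac12|(p,1)|\left(V(D_i)-V(D_j)\right).
\end{equation}

\smallskip

{\em Step 3: Sections and projections that do not depend on $i$.}
Let
$$Z=U\times[-1/4,1/4]\quad\text{and}\quad\Gamma=W\times(0,1/4).$$
If $z\in U$, then $h_T(z)$ and $h_T(-z)$ exceed $3/4$, by (\ref{big}). Hence the polytopes $P_i$ coincide outside $\pm Z$, and
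\begin{equation}\label{secfixed}
P_i\cap v^\perp\ \text{ does not depend on $i$ if }\ v^\perp\cap Z=\emptyset.
\end{equation}
By (\ref{big}), the condition $v^\perp\cap Z=\emptyset$ holds for $v=(p,1)$, where $p$ is any vertex of $T$. Since $Z$ is compact, it also holds for all nearby $v$.

We next show that
\begin{equation}\label{projfixed}
P_i|u^\perp\ \text{ does not depend on $i$ if }\ u\in\Gamma.
\end{equation}
Let $u=(z',s')\in\Gamma$, and let $(z,s)\in\partial P_i$ with $z\in U$. By (i), a facet containing $(z,s)$ has outer normal $(p^+,1)$, or $-(p^-,1)$, or $(x,0)$ with $x\cdot z=h_{D_i}(x)$. By (\ref{big}) and (\ref{eta}),
$$p^+\cdot z'+s'>0,\qquad -p^-\cdot z'-s'>0,\qquad x\cdot z'=h_{D_i}(x)-x\cdot(z-z')>0.$$
So each nonzero outer normal of $P_i$ at $(z,s)$ has positive inner product with $u$. It follows that if $v\in u^\perp\setminus\{o\}$, the face of $P_i$ with outer normal $v$ contains no point above $U$ and, by symmetry, none above $-U$. This face is then contained in $P_j$, whence $h_{P_i}(v)\le h_{P_j}(v)$. Exchanging $i$ and $j$ proves (\ref{projfixed}).

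\smallskip

{\em Step 4: The polytopes $P_i'$ and $Q_i'$.}
The facet $F=F_i(y)$ does not depend on $i$. One of its vertices is $e_n$. The others have the form $(z,1-y\cdot z)$ with $z\in N\cap\partial D_i$, and they lie in $\Gamma$ by (ii), (\ref{big}), and (\ref{eta}). As $\Gamma$ is open, it contains a relative interior point $w_0$ of $F$. For $\ee>0$, let
$$w=w_0+\ee e_n,\qquad E=\conv(F\cup\{w\}),\qquad P_i'=\conv(P_i\cup\{\pm w\}),$$
and
$$Q_i'=(P_i')^\circ=\{q\in Q_i:|w\cdot q|\le1\}.$$
We take $\ee$ so small that $w\in\Gamma$ and the statements in the next two paragraphs hold.

The point $w$ violates the inequality that defines the facet $F$ and strictly satisfies those of all other facets of $P_i$. So $P_i'=P_i\cup\pm E$, and the signed measure
$$\nu=S(P_i',\cdot)-S(P_i,\cdot)$$
does not depend on $i$. As $\ee\to0$, the directions in its support tend to those of $\pm(y,1)$. We may thus assume that $v^\perp\cap Z=\emptyset$ for each $v$ in the support of $\nu$.

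The outer normals of the facets of $Q_i$ at the vertex $(y,1)$ are the vertices of $F$. In particular, the polytopes $Q_i$ coincide near $(y,1)$. The function $w_0\cdot q$ attains its maximum $1$ on $Q_i$ only at that vertex, so the corner $\{q\in Q_i:w\cdot q\ge1\}$ shrinks to $(y,1)$ as $\ee\to0$. Therefore
$$\mu=S(Q_i',\cdot)-S(Q_i,\cdot)$$
does not depend on $i$ either. Its support consists of $\pm e_n$ and finitely many directions of vectors in $\pm\Gamma$. Since $w\cdot(y,1)=1+\ee$, the facet $T\times\{1\}$ loses a piece of positive volume, so
$$\mu(\{e_n\})=\mu(\{-e_n\})=-a$$
for some $a>0$. Moreover, by (iii), the corner misses $u^\perp$ for each facet normal $u$ of $Q_i$, and it plainly misses $w^\perp$. Hence
\begin{equation}\label{unseen}
Q_i'\cap u^\perp=Q_i\cap u^\perp\quad\text{for each facet normal $u$ of $Q_i'$}.
\end{equation}

That $\mu$ and $\nu$ do not depend on $i$ amounts to the relations $Q_i'\,\sharp\,Q_j=Q_j'\,\sharp\,Q_i$ and $P_i'\,\sharp\,P_j=P_j'\,\sharp\,P_i$ mentioned in the introduction.

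\smallskip

{\em Step 5: The two sides of} (\ref{dual}).
By (\ref{polar}) and (\ref{unseen}), $f_{P_i'}=f_{P_i}$ on the support of $S(Q_i',\cdot)$. With (\ref{proj}) and (\ref{projfixed}), this yields
\begin{equation}\label{left}
A_f(Q_i',P_i')-A_f(Q_i,P_i)=\int_{S^{n-1}}f_{P_i}\,d\mu=-2a\,f(D_i)+c_1,
\end{equation}
where $c_1$ does not depend on $i$. On the other side we have
\begin{equation}\label{split}
A_g(P_i',Q_i')-A_g(P_i,Q_i)=\int_{S^{n-1}}g_{Q_i'}\,d\nu+\int_{S^{n-1}}\left(g_{Q_i'}-g_{Q_i}\right)dS(P_i,\cdot).
\end{equation}
By (\ref{polar}), $g_{Q_i}(v)$ and $g_{Q_i'}(v)$ are determined by $P_i\cap v^\perp$ and $(P_i\cup\pm E)\cap v^\perp$, respectively. By (\ref{secfixed}), neither depends on $i$ when $v^\perp\cap Z=\emptyset$. In particular, the first integral in (\ref{split}) does not depend on $i$.

The second integral is a sum over the facets of $P_i$. Let $v=(x,0)$ be the normal of a vertical facet. We have $E\subset N\times\R$, and $e_n$ is the only vertex of $E$ on the $x_n$-axis. By (ii), $x\cdot z$ has a constant nonzero sign on the convex set $N\setminus\{o\}$. Hence $E\cap v^\perp=\{e_n\}\subset P_i$, so $g_{Q_i'}(v)=g_{Q_i}(v)$ and the facet contributes nothing. At the normals of the remaining facets the integrand does not depend on $i$, while their volumes are either independent of $i$ or satisfy (\ref{facetvol}). Thus
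\begin{equation}\label{right}
A_g(P_i',Q_i')-A_g(P_i,Q_i)=b\,V(D_i)+c_2,
\end{equation}
where $b$ and $c_2$ do not depend on $i$.

By (\ref{dual}), the quantities (\ref{left}) and (\ref{right}) are equal. Since $a\ne0$, the polytopes $D_1,D_2,D_3$ are aligned.
\end{proof}

\begin{lem}\label{caps}
Let $D_0\in\cK^k_{os}$ be strictly convex. Each $x_0\in S^{k-1}$ has an open neighborhood $\omega\subset S^{k-1}$ for which there is an $\eta>0$ with the following property. If $D_1,D_2,D_3\in\cK^k_{os}$ satisfy $\delta(D_i,D_0)<\eta$ and their support functions agree on $S^{k-1}\setminus\pm\omega$, then they are aligned.
\end{lem}

\begin{proof}
Let $z_0$ be the only point of $\partial D_0$ with outer normal $x_0$, and let $r$ and $\eta$ be given by Lemma~\ref{key}. By compactness, we can decrease $\eta$ and choose $\omega$ so that
\begin{equation}\label{capsmall}
\{z\in D_0+\eta B^k:x\cdot z\ge h_{D_0}(x)-\eta\}\subset z_0+rB^k\quad\text{for all }x\in\omega.
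\end{equation}
For a finite $o$-symmetric set $M\subset S^{k-1}$, let
$$D_i^M=\{z\in\R^k:x\cdot z\le h_{D_i}(x)\text{ for all }x\in M\}.$$
As $M$ becomes dense, these are polytopes that converge to $D_i$, so we may assume that $\delta(D_i^M,D_0)<\eta$. If $z\in D_i^M\setminus D_j^M$, there is an $x\in M$ with $h_{D_j}(x)<x\cdot z\le h_{D_i}(x)$. Then $x\in\pm\omega$, and (\ref{capsmall}) gives $z\in\pm(z_0+rB^k)$. By Lemma~\ref{key}, the polytopes $D_i^M$ are aligned, and therefore so are their limits.
\end{proof}

\begin{thm}\label{thmDual}
Let $n\ge3$. Two $k$-densities $f$ and $g$ satisfy {\rm(\ref{dual})} if and only if $f=g=cV$ for some $c\in\R$.
\end{thm}

\begin{proof}
If $f=g=cV$, then (\ref{dual}) follows from (\ref{sym}). Suppose conversely that (\ref{dual}) holds.

Let $\mathcal C$ be the set of bodies of class $C^2_+$ in $\cK^k_{os}$, with the $C^2$ topology on support functions, and fix $D_0\in\mathcal C$. Cover $S^{k-1}$ by finitely many sets $\omega_1,\dots,\omega_m$ from Lemma~\ref{caps}, and let $\eta$ be the least of the associated numbers. Put
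$$\mathcal U=\{D\in\mathcal C:\delta(D,D_0)<\eta\}.$$
For $D,D'\in\mathcal U$, write $D\sim_jD'$ if $h_D=h_{D'}$ on $S^{k-1}\setminus\pm\omega_j$.

Each equivalence class of $\sim_j$ contains bodies of different volumes, since one can add to a support function a small, smooth, even, nonnegative function supported in $\pm\omega_j$. By Lemma~\ref{caps}, the map $(V,f)$ therefore sends the class of $D$ into a unique line $l_j(D)$, which is not vertical. If $\omega_i\cap\omega_j\ne\emptyset$, a perturbation supported in $\pm(\omega_i\cap\omega_j)$ shows that $l_i(D)$ and $l_j(D)$ have two points in common. Since $S^{k-1}$ is connected, $l(D)=l_j(D)$ does not depend on $j$. Clearly $l(D)=l(D')$ whenever $D\sim_jD'$ for some $j$.

Let $\chi_1,\dots,\chi_m$ be a smooth partition of unity on $S^{k-1}$, with $\chi_j$ even and supported in $\pm\omega_j$. If $D$ is close enough to $D_0$ in $\mathcal C$, then
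$$h_{D_0}+(\chi_1+\dots+\chi_j)(h_D-h_{D_0})$$
is the support function of a body $D_j\in\mathcal U$, for $j=1,\dots,m$. We have $D_{j-1}\sim_jD_j$ and $D_m=D$, so $l(D)=l(D_0)$.

Thus $f$ agrees with an affine function of $V$ near each point of $\mathcal C$. This function is unique, because $V$ is not constant on any open set. As $\mathcal C$ is connected, there are constants $b$ and $c$ with $f=cV+b$ on $\mathcal C$, and by continuity on $\cK^k_{os}$. Replacing $Q$ by $Q^\circ$ in (\ref{dual}) exchanges the roles of $f$ and $g$, so likewise $g=c'V+b'$.

Finally, fix a polytope $Q\in\cK^n_{os}$ and apply (\ref{dual}) to $tQ$. By (\ref{sym}),
$$(c-c')A_V(Q,Q^\circ)+b\,t^kS(Q,S^{n-1})-b'\,t^{-k}S(Q^\circ,S^{n-1})=0$$
for all $t>0$. Hence $b=b'=0$ and $c=c'$.
\end{proof}

Theorem~A is the case in which $f=g$ is an area. Combining Theorems~\ref{thmCrofton}, \ref{thmMin}, and~\ref{thmDual} with Proposition~\ref{known}, we obtain the following statement.

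\begin{cor}\label{all}
Let $n\ge3$ and let $f$ be a $k$-area that gives the usual area in Euclidean space, that is, $f(B^k)=1$. Then each of the duality, Crofton, and minimality properties holds if and only if $f$ is the Holmes-Thompson area.
\end{cor}

It is part of our definition that the area of a piece of a hyperplane depends only on the norm induced in that hyperplane. The last example shows that Theorems~A and~B fail without this requirement.

\begin{ex}\label{exLast}
In the space with unit ball $K$, multiply the Holmes-Thompson area of every hypersurface by $V(K)V(K^\circ)/V(B^n)^2$. This way of measuring hypersurfaces is continuous in $K$, is preserved by linear isometries between normed spaces, and gives the usual area in Euclidean space. It has a Crofton formula in each space. Since the factor is the same for $K$ and $K^\circ$, it also gives dual unit spheres equal areas. However, the factor is not constant.
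\end{ex}

\end{document}
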